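# Quantum low-density parity-check codes achieving the hashing bound under sum-product decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that the sum-product algorithm, with no post-processing, can decode quantum low-density parity-check (LDPC) codes at every rate that stabilizer codes achieve on a Pauli channel. In particular, it achieves the hashing bound of the depolarizing channel. The Tanner graphs have bounded degrees, every qubit is noisy, and decoding ends after logarithmically many iterations with stretched-exponentially small block error probability. The construction uses redundant checks and an arbitrarily small fraction of auxiliary qubits. The result holds for both the binary and the quaternary forms of the algorithm.

## I. Introduction

This paper settles the question of whether quantum LDPC codes can have a threshold, and can reach the hashing bound, under the unmodified sum-product algorithm, also called belief propagation. We answer both parts affirmatively.

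Classical LDPC codes [1] can achieve capacity under this algorithm [2]. A quantum analogue has been sought since the work of MacKay, Mitchison, and McFadden [3]. Poulin and Chung [4] identified two obstacles. The commutation relations force short cycles, and low-weight stabilizers create equivalent corrections between which the decoder fails to choose. Belief propagation shows no threshold on the toric code [5], and the related min-sum decoder provably fails there on errors of constant weight [6]. It is commonly held that a second decoder is needed to obtain a threshold [7], such as ordered statistics post-processing [5,8].

Recent work has approached the problem from several directions. Thresholds have been reported for message passing on the matching graph of a surface code [9] and for belief propagation combined with local feedback [10]. Komoto and Kasai [11] come close to the hashing bound in simulations. Kasai [12] proves convergence of seeded density evolution at the hashing bound of the erasure channel, leaving finite codes and block errors open. Mittal, Srivastava, Tulsiani, and Wootters [13] prove that quantum LDPC codes reach the hashing bound on Pauli channels, but not under sum-product decoding. To our knowledge, no quantum LDPC family of positive rate was known to have vanishing block error probability under this decoder at any fixed positive depolarizing probability.

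Our method is to choose the checks so that the sum-product algorithm executes a prescribed decoder. The prescribed decoder belongs to a concatenated code, as in [13], and its outer stage is due to Leverrier and Zémor [14]. A grid of commuting checks allows the estimates to be stored and rewritten, while trees of auxiliary qubits control when each check takes effect. Duplicated checks [15], overcomplete check matrices [16], and auxiliary nodes [17] have all been used to improve decoding in simulations. The parity bit that we append to each column resembles the extra column of [3].

The result is an existence theorem. Its constants are very large, the graph depends on the channel, and syndromes are assumed noiseless. The auxiliary qubits are not entangled with the data, and some checks have weight one.

Section II states the main theorem and converts a decoder into a program. Section III builds a Tanner graph from the program. Section IV analyzes its decoding performance, and Section V gives concluding remarks. Appendix A constructs the underlying codes, and Appendix B lists the parameters.

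## II. Quantum LDPC codes and register programs

In this section we fix the decoder and reduce the main theorem to a statement about simple programs.

### A. Preliminaries

Let $p=(p_I,p_X,p_Y,p_Z)$ be a memoryless Pauli channel. We assume throughout that all four probabilities are positive and that $p_I>1/2$. Let $R_s(p)$ be the supremum of the rates at which stabilizer codes have vanishing error probability under optimal decoding. It is at least the *hashing bound* $1-H(p)$ [18], and it is larger for some very noisy depolarizing channels [19].

An error $e$ assigns bits to the two *variables* $x_q,z_q$ of each qubit $q$. We identify a stabilizer element with a *check*, namely the set of variables whose sum is its syndrome bit. A *check list* is a list of checks generating the stabilizer group. As in [20], the list may be redundant, since the extra syndrome bits can be computed classically. A family of lists has *bounded degree* if the check sizes and the numbers of checks per variable are bounded.

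Let $\ell_v$ be the prior log-likelihood ratio of the variable $v$. Put
$$\ell_0=\log\frac{p_I}{1-p_I},\qquad B=\log\frac{p_I}{\min p},\qquad \eta=\ell_0/4,$$
so that $0<\ell_0\le\ell_v\le B$. Write $\boxplus_i a_i=2\,\mathrm{artanh}\prod_i\tanh(a_i/2)$, with the empty expression equal to $+\infty$.

The *binary sum-product decoder* starts from $\nu^0_{v\to c}=\ell_v$ and iterates
$$\nu^t_{c\to v}=(-1)^{\mathrm{syn}(c)}\boxplus_{u\in c\setminus\{v\}}\nu^{t-1}_{u\to c},\qquad \nu^t_{v\to c}=\ell_v+\sum_{c'\ni v,\ c'\ne c}\nu^t_{c'\to v}.$$
It estimates $e_v=1$ when the posterior $\ell_v+\sum_c\nu^t_{c\to v}$ is negative. It stops as soon as its estimate has the observed syndrome. Decoding succeeds if the estimate differs from $e$ by a stabilizer element. The quaternary decoder is recalled in Subsection IV B.

**Theorem 1.** *For every $R<R_s(p)$ there exist $\xi>0$ and an infinite family of stabilizer codes with check lists of bounded degree such that the code of length $n$ has rate at least $R$ and distance at least $n^\xi$, and the following holds. With probability at least $1-\exp(-n^\xi)$, the sum-product decoder, binary or quaternary, stops after $O(\log n)$ iterations and succeeds.*

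For the depolarizing channel with error probability $f$, this covers every rate below $1-h_2(f)-f\log_2 3$.

For the analysis we multiply all messages at $v$ by $(-1)^{e_v}$. Then every syndrome bit is zero, the prior of $v$ is $(-1)^{e_v}\ell_v$, and the signs of the posteriors describe the residual error. By induction, every infinite message is $+\infty$, so all sums are defined. We also use the standard bounds
$$\min_i|a_i|-\log d\ \le\ \bigl|\boxplus_{i=1}^d a_i\bigr|\ \le\ \min_i|a_i|. \tag{1}$$

### B. Register programs

A *local decoder* for codes of length $N_0$ has $O(N_0)$ memory bits, initially zero, and a bounded list of rounds. A round replaces each memory bit by a Boolean function of boundedly many memory and syndrome bits. Each function vanishes on the zero input, and each bit is read by boundedly many functions. After a fixed sequence of $O(\log N_0)$ rounds, $2N_0$ designated bits contain the correction.

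A *base family with column size $r$*, where $r$ is even, is an infinite family of stabilizer codes of length $N_0$ and distance $\Omega(N_0)$. It must have check lists of bounded degree and a local decoder, subject to two conditions.

1. The variables have two partitions into sets of size $r$, called *columns* and *rows*. Each of these sets is a listed check consisting only of $x$-variables or only of $z$-variables. A row and a column share at most one variable.
2. With probability $1-\exp(-\Omega(N_0))$, the error $e$ is *good*. This means that the decoder corrects $e+u$ for every sum $u$ of indicator vectors of columns.

**Proposition 2.** *For every $R<R_s(p)$ there exist base families of rate at least $R$ with arbitrarily large column size.*

This is proved in Appendix A. Theorem 1 follows from it and the next result.

**Theorem 3.** *Given a base family of rate at least $R$ and column size $r$, and given $\varepsilon>0$, the conclusion of Theorem 1 holds with rate at least $R-6\cdot10^4/r-\varepsilon$.*

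To prove Theorem 3, take $M'$ *cells*, each consisting of $M$ copies of a base code. There are $N=MM'N_0$ data qubits. Here $M$ is a constant, and $M'$ will be polynomial in $N_0$.

An *auxiliary variable* is the variable $x_q$ of a new qubit $q$ for which $Z_q$ is added to the stabilizer. Such a qubit passes through the channel like any other. Its variable $z_q$ lies in no check and does not affect success. Adding these qubits preserves the dimension and the distance.

Append an auxiliary *parity bit* to each column. Give each cell $\kappa N_0$ *registers*, each consisting of three auxiliary variables. The extended columns and the registers are called *groups*. Every group is a check of odd size at most $r+1$. A *state* $y$ assigns a bit to every variable in a group, and it is *even* if every group has even parity. The value of a register is its first bit.

An *operation* has a target group $g$ and, for each $v\in g$, three *operation checks* that meet $g$ exactly in $v$. It replaces $y_v$ by the majority of the three parities of $y$ on these checks with $v$ removed. The variables of these checks outside $g$ are its *sources*. We use two kinds of operation.

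- A *register operation* writes the same majority into the first two bits of a register and zero into the third. It can clear a register, copy a parity bit, or read the parity of a base check. It can also compute the sum or the product of two register values, since $ab=\mathrm{maj}(a,b,0)$.
- A *column operation* uses, for each data variable $v$ of the column, three copies of the row of $v$ extended by a register value $\rho_v$. For the parity bit $w$ it uses three copies of $\{w,\rho_w\}$. Suppose that $\rho_v$ equals the parity of the row plus $f_v$, and that $\rho_w=y_w+\sum_v f_v$. Then the operation adds $f$ to the column and keeps the state even.

A *batch* is a set of operations with distinct targets, such that no target contains a source of any operation in the batch.

**Lemma 4.** *For a constant $\kappa$ independent of $M$, there is a program of $T=O(\log N_0)$ batches, drawn from a bounded list, with the following properties.*

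*(a) The operation checks have bounded size, and each variable lies in at most $\Delta=O(1)$ of them, counted over the list. Together with the groups, they generate the stabilizer.*

*(b) Suppose that the program starts in an even state whose data part is $e+u$, where $e$ is good in each copy and $u$ is a sum of columns. Then every state is even. In the final state, the data part is a stabilizer element and all auxiliary bits are zero.*

*The constants may depend on $M$ but not on $M'$.*

**Proof.** All cells work in parallel. Each cell treats its $M$ copies in turn, reusing its registers. For one copy, clear the registers, read the syndrome of the current state, and run the local decoder.

Each function in a round is a polynomial over $\mathbb F_2$ without constant term. It can therefore be evaluated by boundedly many sums and products in private registers and then copied back. Thus each round takes boundedly many batches.

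To add the resulting correction, color the columns with boundedly many colors so that columns meeting a common row have different colors. For each color, compute the values $\rho_v,\rho_w$ and execute the column operations as one batch.

After the last copy, clear the registers. The data part is now a stabilizer element, so it satisfies every column check. Evenness then forces the parity bits to vanish. This proves (b).

The bounds in (a) follow from locality. The clearing operations supply the singleton checks on the registers, the reading operations then supply the base checks, and the groups supply the parity bits. ∎

## III. Tanner graphs for register programs

This section constructs the check list. Subsection III A gives a device that turns checks on at a prescribed time. Subsection III B gives a device that controls the magnitudes of their messages. Subsection III C assembles the graph.

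Put $\delta=2\,\mathrm{artanh}(\tanh(\ell_0/4)^r)$. For a large integer $k\ge\Delta$, define
$$\lambda=200k,\qquad s=\lambda/4,\qquad K=32\lambda,\qquad C=144+64Bs^2 .$$
We choose $k$, and then an integer $m$, so that
$$(s-1)\delta\ge2\log r+4B+1,\qquad 2^m\ge10(K+sC+\Delta). \tag{2}$$
All asymptotic statements refer to $N\to\infty$ with these constants fixed.

### A. Switches

A *switch of delay $d$ with $h$ outputs* is a forest with levels $0,\dots,d-1$. Level $i$ has $\lceil h/2^{d-1-i}\rceil$ nodes, and each node has at most two children. Each node is a block of $P$ new auxiliary variables.

Every variable at level zero has a check of weight one. If $F$ is the parent of a block $F'$, then $F\cup\{v\}$ is a check for each $v\in F'$. The *outputs* are the blocks at the last level. The switch has at most $P(2h+d)$ variables.

We *attach* a check to the switch by adding one output block to it. Each output is used for at most $b$ checks. Let $\Gamma$ bound the number of checks on any qubit of the complete graph, and require
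$$2\Gamma\,\mathrm{artanh}\bigl(\tanh(B)^{P-1}\bigr)\le\eta. \tag{3}$$
We choose $b$ after all the constants above, so that $\Gamma=b+2P+1$ suffices. Hence (3) holds with $P=O(\log b)$.

**Lemma 5.** *At times $t\le d$, an attached check sends messages of magnitude at most $\eta/\Gamma$. At times $t>d$, it sends its original members the messages it would send without the output block. An output variable receives messages of total magnitude at most $\eta$ at each time $t<d$. Every variable of the switch has posterior $+\infty$ at times $t\ge d$.*

**Proof.** We show by induction on time that a block at level $i$ receives messages of magnitude at most $\eta/\Gamma$ at times $t\le i$. Its outgoing messages at those times then have magnitude at most $2B$.

By (3), a check containing the whole block sends messages of magnitude at most $\eta/\Gamma$ through time $i+1$, whatever its other inputs are. For $i\ge1$, every check meeting the block contains either the whole block or its whole parent. This completes the induction.

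The checks of weight one send $+\infty$ from time one onward, and this value advances by one level per iteration. The remaining assertions follow because an input $+\infty$ does not affect $\boxplus$. ∎

We call an attached check *closed* at times $t\le d$ and *open* afterwards.

### B. Lines

A *level function* takes values $\theta(t)\in\{1,2^{-1},\dots,2^{-2m}\}$ and satisfies $\theta(t+1)\ge\theta(t)/2$. A *line* with this level function is a tree of new auxiliary variables in which every edge is a check of weight two. Its root has two parts below it.

- The *distribution part* is a binary tree whose leaves, called *ports*, all have depth $D$. With $h$ ports, it needs at most $2h+D$ nodes below the root.
- The *source part* has $a_j=4^m\theta(D+j)\lambda^j$ nodes at depth $j$, for $1\le j\le J$. One node at depth $J$ has a check of weight one.

Since $100k\le a_{j+1}/a_j\le4^m\lambda$, the source part can be given bounded degree.

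The ports are arranged in pairs. We *gate* a check by adding a pair of ports to it, and each pair gates at most $k$ checks. The complete graph will have $O(N)$ ports. Choose $D$ so that $2^D=\Theta(N)$ exceeds their number. Let $j_0$ be the least integer with $\lambda^{j_0}\ge2^{2D/3}$, and put
$$t_0=D+j_0,\qquad t_1=t_0+3mT,\qquad J=t_1-D,\qquad t_2=t_1+J+1 .$$

The signed priors of the auxiliary variables are independent. Their common mean $\mu$ is positive, because $p_X+p_Y<1/2$. Define
$$S_t=4^m\mu\lambda^{t-D},$$
so that $\mu a_{t-D}=\theta(t)S_t$.

**Lemma 6.** *Suppose that all gated checks are attached to a switch of delay $t_0$. Except with probability $\exp(-\Omega(N^{2/3}))$, every message from a port to a gated check satisfies*
$$0.9\,\theta(t)S_t\le\nu^t\le1.1\,\theta(t)S_t\qquad(t_0\le t\le t_1). \tag{4}$$
*These messages are $+\infty$ for $t>t_1$, and every variable of the line has posterior $+\infty$ at time $t_2$.*

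**Proof.** A check of weight two passes each message on unchanged. Hence, for $t\le t_1$, the message from a port $v$ at time $t$ is the sum of two kinds of term. The first kind consists of the priors of the nodes within distance $t$ of $v$. The second consists of the messages that ports $v'$ received from gated checks at time $t-\mathrm{dist}(v,v')$, omitting the message to $v$ from the addressed check.

Write $t=D+j$, where $j\ge j_0$. The source part has between $a_j$ and $1.02a_j$ nodes within distance $t$. By Hoeffding's inequality and a union bound over $j$, their priors sum to between $0.99$ and $1.03$ times $\theta(t)S_t$, outside an event of the stated probability.

The distribution part has at most
$$\sum_{i=0}^{t}2^{\min(i,t-i)+1}\le8\cdot2^{t/2}$$
nodes within distance $t$. Each contributes at most $2B$, including any messages from closed checks. Since $\lambda\ge2^7$, we have $2^{t/2}/\lambda^j\le2^{D/2-13D/21}$. This contribution is therefore $o(\theta(t)S_t)$.

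By (1), an open check sends a port a message no larger in magnitude than the preceding message from its partner. There are at most $2^i$ ports at distance $2i$ from $v$. By induction on $t$, the open checks contribute at most
$$\sum_{i\ge0}2^ik\cdot1.1\,(100k)^{-2i-1}\theta(t)S_t\le0.02\,\theta(t)S_t$$
in absolute value. This proves (4).

Finally, the infinite message from the source part reaches every port at time $D+J+1=t_1+1$. It reaches every node by time $t_2$. ∎

### C. The check list

Divide the interval $[t_0,t_1]$ into $T$ *cycles* of length $3m$, one for each batch of the program. Index the times in a cycle by $i=0,\dots,3m$, with consecutive cycles sharing an endpoint.

Each listed batch has a *batch line*. During a cycle in which that batch is executed, its level is $2^{m-i}$ for $m\le i\le3m$. At all other times its level is $4^{-m}$.

Place two groups in the same class if they are targets of the same listed batches. Each class has a *hold line*. During a cycle in which its groups are targets, its level is $2^{-i}$ for $0\le i\le m$. At all other times its level is one. There are boundedly many lines in total.

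Let $j_1$ be the least integer with $(s-1)^{j_1-1}\ge16S_{t_0}$, and put $t_-=t_0-j_1$. Since $S_{t_0}=O(2^{2D/3})$, we have $t_-\ge1$ for large $N$.

The check list consists of the following, together with the internal checks of the lines and switches.

1. Each group has $s$ copies called *keepers*. They are attached to a switch of delay $t_-$.
2. Each group has $K$ copies called *hold checks*. They are gated by its hold line and attached to a switch of delay $t_0$.
3. The operation checks of each listed batch are gated by its batch line and attached to the switch of delay $t_0$.

We add a third switch, of delay $t_2$, with $\lceil\sqrt N\rceil$ outputs and no attached checks. Its purpose is to prevent early stopping. Choose $M'$ polynomial in $N_0$ and large enough that $\lambda^{3mT}\le N^{1/4}$.

**Lemma 7.** *This is a check list of bounded degree. The constants can be chosen so that there are at most $(6\cdot10^4/r+\varepsilon)N$ auxiliary qubits.*

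**Proof.** The degrees are bounded by construction. The internal checks generate the singleton check of every line and switch variable. Lemma 4(a) then shows that the list generates the stabilizer.

There are $2N/r+\kappa N/M$ groups. Each requires $2K/k=12800$ ports and hence $25600$ distribution nodes, apart from $O(\log N)$ nodes overall. The batch lines require $O(\Delta N/k)$ distribution nodes. The source parts have $O(\lambda^J)=O(N^{11/12})$ nodes. The switches have $O(NP/b)+o(N)$ variables.

The number of auxiliary qubits divided by $N$ is therefore at most
$$51202/r+O(1/M)+O(\Delta/k)+O((\log b)/b)+o(1).$$
Each implied constant depends only on parameters chosen earlier. Choose $M$, $k$, and $b$ large, in this order. ∎

## IV. Performance

We now show that the decoder executes the program. Throughout this section we assume that (4) holds for every line.

### A. The binary decoder

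A message from $v$ *agrees with* a state $y$ if its sign is $(-1)^{y_v}$. Call time $t$ *ready with state $y$* if the following conditions hold:

- the state $y$ is even;
- every message from a group variable agrees with $y$ and has magnitude at least $16S_t$;
- every message from a group variable to a keeper has magnitude at most $CS_t$.

**Lemma 8.** *Time $t_0$ is ready with a state whose data part is $e+u$, where $u$ is a sum of columns.*

**Proof.** Through time $t_-$, all checks on group variables are closed. The messages from these variables therefore agree with $e$ and have magnitudes in $[\ell_0/2,2B]$.

At time $t_-+1$, each keeper sends each member the product of the other members' signs, with magnitude at least $\delta$. Through time $t_0$, the prior and the closed checks contribute at most $2B$. By (2), the keepers dominate.

Thus a group of even parity retains its signs, and a group of odd parity reverses all of them. Since every group has odd size, the resulting state is even, and its data part has the required form.

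Let $L_j$ be the least magnitude of a message from a group variable at time $t_-+j$. Let $U_j$ be the greatest magnitude of such a message to a keeper. The keepers now reinforce the current signs, and (1) gives
$$L_{j+1}\ge(s-1)(L_j-\log r)-2B,\qquad U_{j+1}\le(s-1)U_j+2B .$$
Put $L_*=2\log r+2B$. Then $L_1\ge L_*+1$ by (2), and $L_{j+1}-L_*\ge(s-1)(L_j-L_*)$. Hence
$$L_j\ge(s-1)^{j-1},\qquad U_j\le4B(s-1)^j .$$
At $j=j_1$ these bounds give $L_j\ge16S_{t_0}$ and $U_j\le64Bs^2S_{t_0}\le CS_{t_0}$. ∎

**Lemma 9.** *Suppose that a cycle begins ready with state $y$, and that its batch transforms $y$ into an even state $y'$. Then the cycle ends ready with state $y'$.*

**Proof.** Let $\theta_g(t)$ be the level of the hold line of a group $g$. Let $\omega_g(t)$ be the maximum, over $v\in g$, of the sum of the levels of the operation checks containing $v$. By (1) and (4), these checks contribute at most $1.1\,\omega_g(t)S_t$ in absolute value at time $t+1$. This bound holds whatever their other inputs are.

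*An upper bound.* We claim that the messages from $g$ to its keepers have magnitude at most $C\theta_g(t)S_t$. This holds at the start of the cycle. If it holds at time $t$, then these magnitudes at time $t+1$ are at most
$$B+\bigl(sC\theta_g(t)+1.1K\theta_g(t)+1.1\,\omega_g(t)\bigr)S_t .$$
The schedule gives $\theta_g(t)\le2\theta_g(t+1)$ and $\omega_g(t)\le\Delta\theta_g(t+1)$. Since $S_{t+1}=\lambda S_t$, the displayed quantity is at most $(C/2+71)\theta_g(t+1)S_{t+1}$. The claim follows because $C\ge144$.

*Holding a group.* Say that $g$ has *strength* $\sigma$ at time $t$ if its messages to its keepers and hold checks agree with an even assignment and have magnitude at least $\sigma S_t$. Put $\gamma=\min(\sigma,\theta_g(t))$. In every application, $\gamma$ is bounded below by a positive constant.

By (1) and (4), each hold check reinforces the assignment with magnitude at least $0.8\gamma S_t$. The keepers also reinforce it. Suppose that
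$$\omega_g(t)\le K\gamma/4. \tag{5}$$
Then every message from $g$ at time $t+1$ agrees with the same assignment and has magnitude at least
$$\bigl(0.8(K-1)-0.275K\bigr)\gamma S_t-B\ \ge\ K\gamma S_t/2\ =\ 16\gamma S_{t+1}. \tag{6}$$

For a group that is not a target, $\gamma=1$ and $\omega_g\le\Delta\le K/4$ throughout the cycle. Such a group retains its assignment, and all its messages have magnitude at least $16S_t$.

For a target at a step $i<m$, induction gives $\gamma=2^{-i}$, while $\omega_g\le\Delta4^{-m}\le2^{-m}$. So (5) also holds at these steps.

*Writing a target.* Let $t$ be the time with $i=m$, and let $v$ belong to a target. No source belongs to a target. Hence the three operation checks for $v$ send the signs of the three prescribed parities, with magnitudes in $[0.8S_t,1.1S_t]$. Their sum has the majority sign and magnitude at least $(1.6-1.1)S_t=S_t/2$.

By the upper bound and (2), all other terms have total magnitude at most
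$$B+\bigl(sC2^{-m}+1.1K2^{-m}+1.1\Delta4^{-m}\bigr)S_t<S_t/4 .$$
Every message to a keeper or hold check includes all three operation messages. Thus the target has strength $1/(4\lambda)$ at time $t+1$, with the assignment $y'$.

*Restoring its strength.* For $i>m$, each target variable lies in exactly three checks of the current batch, each of level at most $1/2$. Hence
$$\omega_g\le\frac32+\Delta4^{-m}\le2=\frac K4\cdot\frac1{4\lambda},$$
and (5) holds. By (6), $\gamma$ is multiplied by $16$ at each step until it reaches one. Since $2^m\ge4\lambda$, it does so by $i=2m+1$. At $i=3m$, all the conditions for readiness hold. ∎

**Proof of Theorem 3 for the binary decoder.** Assume that $e$ is good in every copy. By Lemmas 4, 8, and 9, time $t_1$ is ready with a state $y^*$. Its data part is a stabilizer element and its auxiliary bits are zero. Extended by zero on the lines and switches, $y^*$ satisfies every check.

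From time $t_1$ onward, all port messages to gated checks are positive. Every check therefore reinforces $y^*$ on the group variables. The keepers alone maintain magnitudes of at least $16S_{t_1}$, so this agreement persists. At time $t_2$, all line and switch variables have posterior $+\infty$. The estimate at that time has the observed syndrome and differs from $e$ by a stabilizer element.

It remains to exclude an earlier stop. Except with probability $\exp(-\Omega(\sqrt N))$, some output variable $v$ of the third switch has $e_v=1$. By Lemma 5, its estimate is zero at all times before $t_2$. The singleton $\{v\}$ is generated by the check list, so no earlier estimate has the observed syndrome.

The total failure probability is at most
$$MM'\exp(-\Omega(N_0))+\exp(-\Omega(\sqrt N)).$$
The length $n$ is $\Theta(N)$ and is polynomial in $N_0$. The distance is $\Omega(N_0)$, and $t_2=O(\log n)$. Lemma 7 gives the rate. ∎

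### B. The quaternary decoder

The quaternary decoder [4] has one variable node per qubit. A check acting on that qubit as $Z$, $X$, or $Y$ constrains $x$, $z$, or $x\oplus z$, respectively. Let $A_x,A_z,A_y$ be the sums of the incoming messages of these three kinds. The belief is proportional to
$$p(x,z)\exp\bigl(-xA_x-zA_z-(x\oplus z)A_y\bigr).$$
The message to a check is the log-likelihood ratio of the bit that it constrains, computed with that check's own message omitted. The estimate maximizes the belief. The rule at the checks is unchanged.

The displayed formula gives three facts.

1. On an auxiliary qubit, $A_z=A_y=0$ and the message rule is the binary one.
2. The log-likelihood ratio of $x$ differs from $A_x$ by at most $B+|A_y|$. It differs from its prior by at most $|A_x|+|A_z|+|A_y|$. The same statements hold for $z$.
3. Suppose that $A_x$ and $A_z$ favor a given pair of bits. The three log-likelihood ratios, signed in favor of that pair, are then at least $\min(|A_x|,|A_z|)-B-\log2-|A_y|$. The last term may be dropped if $A_y$ also favors the pair.

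**Proof of Theorem 3 for the quaternary decoder.** The first fact preserves Lemmas 5 and 6. Only operation checks that read a base check can act on a qubit as $Y$. In Lemmas 8 and 9, their messages to data variables were bounded in absolute value. By the second fact, all the estimates for messages about $x$ and $z$ therefore remain valid. We impose readiness only on those messages.

The writing step needs one additional estimate, for a source qubit on which an executed check acts as $Y$. Neither variable of this qubit belongs to a target. At the writing time $t$, both $A_x$ and $A_z$ therefore agree with the state and have magnitude at least $(0.8K-1.1\Delta)S_{t-1}$. Also, $|A_y|\le1.1\Delta S_{t-1}$. By the third fact, its message has the correct sign and magnitude at least $16S_t$, as required.

After time $t_1$, all incoming messages favor $y^*$. The third fact preserves this agreement, and the maximizing estimate on the data is correct. Before time $t_2$, the outputs of the third switch have $|A_x|\le\eta<\ell_0$, so their estimate is the identity. The stopping argument is unchanged. ∎

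## V. Conclusion

We have shown that short cycles and degeneracy impose no asymptotic loss of rate on sum-product decoding, provided that the code and its check list may both be designed. Every rate achievable by stabilizer codes is achievable with bounded degrees and logarithmically many iterations.

The proof does not show that the usual check matrices of known quantum LDPC codes have thresholds. It also uses unclipped messages and gives only polynomial distance. It remains open whether the same rates can be reached without unentangled qubits, with linear distance, or with degrees of practical size.

## Appendix A: Existence of base families

Here we prove Proposition 2. The outer codes come from the following result.

**Theorem 10 (Leverrier and Zémor [14]).** *For every $\varepsilon>0$ there exist $\alpha>0$ and an infinite family of CSS codes of rate at least $1-\varepsilon$, with linear distance and check lists of bounded degree. They have a local decoder that corrects every error affecting at most a fraction $\alpha$ of the qubits.*

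These are the quantum Tanner codes with the parallel decoder of Theorems 1 and 3 in the arXiv version of [14]. That decoder is local in our sense. Each vertex first computes a minimum-weight error on its bounded neighborhood. Four vertex classes then take turns updating a mismatch vector for logarithmically many rounds. Ties may be broken by a fixed rule, and a vertex that sees only zeros makes no change.

**Lemma 11.** *Let $R'<R_s(p)$ and $\alpha>0$. For arbitrarily large even $W$, there is a stabilizer code of length $W^4$ and rate at least $R'$ with rows and columns of size $W^2$ as in condition 1 of Subsection II B. It has a decoder that maps the zero syndrome to zero and for which the error is good with probability at least $1-\alpha/2$.*

**Proof.** Take a long stabilizer code of rate at least some fixed $R''\in(R',R_s(p))$ and failure probability at most $\alpha/4$. Pad it with qubits in the state $|0\rangle$ to the next length $W^4$ with $W$ even. This changes the rate by $o(1)$. Let $\mathcal S$ be its stabilizer and $\mathcal T$ the set of errors that its decoder corrects. Orthogonal complements below are symplectic.

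Index the qubits by $\{1,\dots,W\}^4$. On the $x$-variables, obtain the columns by varying coordinates $1,2$ and the rows by varying coordinates $3,4$. On the $z$-variables, obtain the columns by varying coordinates $1,3$ and the rows by varying coordinates $2,4$.

A set of the first kind and a set of the second kind share either zero or $W$ qubits. These $4W^2$ checks therefore commute. Let $\mathcal G$ be the span of their operators. Let $\mathcal U$ be the span of the indicator vectors of the $2W^2$ columns, regarded as errors.

Put $\mathcal S_1=\mathcal S\cap\mathcal G^\perp$, which has codimension at most $4W^2$ in $\mathcal S$. Starting from $\mathcal S_1+\mathcal G$, adjoin $11W^2$ vectors in succession. Choose each uniformly from the orthogonal complement of the current span. The result is a stabilizer $\mathcal S'$ encoding at most $15W^2$ fewer qubits than $\mathcal S$. For large $W$, its rate is at least $R'$.

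Fix $e\in\mathcal T$, and consider the vectors
$$d=e+e'+u\in\mathcal S_1^\perp,\qquad e'\in\mathcal T\cup\{0\},\quad u\in\mathcal U .$$
For fixed $u$, the vector $e'$ has at most $2^{4W^2}$ possible syndromes with respect to $\mathcal S$. Members of $\mathcal T$ with the same syndrome are congruent modulo $\mathcal S$. Hence the vectors $d$ occupy at most
$$2^{2W^2}(2^{8W^2}+1)\le2^{10W^2+1}$$
cosets of $\mathcal S_1$.

As long as $d$ lies outside the current span, the next random vector commutes with it with probability $1/2$. Thus
$$\Pr\bigl[d\in\mathcal S'^\perp\setminus\mathcal S'\bigr]\le2^{-11W^2}.$$
This event depends only on the coset of $d$ modulo $\mathcal S_1$. The probability that it occurs for some $d$ is at most $2^{1-W^2}$. Averaging over $e$, we can fix $\mathcal S'$ so that, with probability at least $1-\alpha/2$, the error lies in $\mathcal T$ and has no such $d$.

Decode a syndrome to a member of $(\mathcal T\cup\{0\})+\mathcal U$ having that syndrome, choosing zero for the zero syndrome. If there is no such member, return any vector with that syndrome. For each error just described, this decoder corrects $e+u$ for all $u\in\mathcal U$. ∎

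**Proof of Proposition 2.** Choose $R'<R_s(p)$ and $\varepsilon>0$ with $(1-\varepsilon)R'\ge R$. Take the outer codes of Theorem 10 and an inner code from Lemma 11.

Use one inner block for each position of the outer code, and one copy of the outer code for each logical qubit of the inner code. List the inner checks, including the rows and columns. Also list the outer checks, expressed through fixed inner logical operators. This gives bounded degree, linear distance, and rate at least $R$.

Decode the inner blocks and update the outer syndromes. Then run the outer decoders and lift their corrections. Since the inner length is constant, this is a local decoder.

The inner blocks are independently good with probability at least $1-\alpha/2$. Except with probability $\exp(-\Omega(N_0))$, at most a fraction $\alpha$ of them are not good. On this event the outer decoders succeed, whichever sum of columns is added to the error. ∎

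## Appendix B: Parameters

The parameters are chosen in the following order. Those above the last row are independent of the code length.

| Parameters | Role | Requirement |
|---|---|---|
| $r,\ \kappa$ | Column size and register count | Proposition 2 and Lemma 4 |
| $M,\ \Delta$ | Copies per cell and operation degree | $\kappa/M$ small |
| $k,\ \lambda,\ s,\ K,\ C$ | Port load, growth factor, multiplicities, and message bound | $\Delta/k$ small and (2) |
| $m$ | One third of the cycle length | (2) |
| $b,\ P$ | Switch load and block size | $P/b$ small and (3) |
| $N_0,\ M'$ | Base length and number of cells | $N_0\to\infty$ and $\lambda^{3mT}\le N^{1/4}$ |

## References

[1] R. G. Gallager, IRE Trans. Inf. Theory **8**, 21 (1962).

[2] S. Kudekar, T. Richardson, and R. Urbanke, IEEE Trans. Inf. Theory **59**, 7761 (2013).

[3] D. J. C. MacKay, G. Mitchison, and P. L. McFadden, IEEE Trans. Inf. Theory **50**, 2315 (2004).

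[4] D. Poulin and Y. Chung, *On the iterative decoding of sparse quantum codes*, arXiv:0801.1241.

[5] J. Roffe, D. R. White, S. Burton, and E. T. Campbell, *Decoding across the quantum LDPC code landscape*, arXiv:2005.07016.

[6] J. du Crest, M. Mhalla, and V. Savin, *A blindness property of the min-sum decoding for the toric code*, arXiv:2406.14968.

[7] L. Caune, B. Reid, J. Camps, and E. Campbell, *Belief propagation as a partial decoder*, arXiv:2306.17142.

[8] P. Panteleev and G. Kalachev, Quantum **5**, 585 (2021).

[9] P. Hack, L. Menti, F. Lazaro, and A. Paler, *Achieving thresholds via standalone belief propagation on surface codes*, arXiv:2603.05381.

[10] S. Midha and D. A. Abanin, *Local autonomous inference machines for quantum LDPC codes*, arXiv:2609.38139.

[11] D. Komoto and K. Kasai, *Quantum error correction near the coding theoretical bound*, arXiv:2412.21171.

[12] K. Kasai, *Spatially coupled MacKay–Neal/Hsu–Anastasopoulos CSS codes achieve the quantum-erasure hashing bound by seeded BP decoding*, arXiv:2606.32001.

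[13] T. Mittal, S. Srivastava, M. Tulsiani, and M. Wootters, *Random quantum LDPC codes approaching the Gilbert–Varshamov bound*, arXiv:2610.02648.

[14] A. Leverrier and G. Zémor, *Decoding quantum Tanner codes*, arXiv:2208.05537.

[15] A. Rigby, J. C. Olivier, and P. Jarvis, *Modified belief propagation decoders for quantum low-density parity-check codes*, arXiv:1903.07404.

[16] S. Miao, A. Schnerring, H. Li, and L. Schmalen, *Neural belief propagation decoding of quantum LDPC codes using overcomplete check matrices*, arXiv:2212.10245.

[17] D. Tandler, P. Bezner, and S. ten Brink, *Auxiliary nodes for BP decoding of quantum LDPC codes*, arXiv:2607.12187.

[18] C. H. Bennett, D. P. DiVincenzo, J. A. Smolin, and W. K. Wootters, Phys. Rev. A **54**, 3824 (1996).

[19] D. P. DiVincenzo, P. W. Shor, and J. A. Smolin, Phys. Rev. A **57**, 830 (1998).

[20] Y. Fujiwara, D. Clark, P. Vandendriessche, M. De Boeck, and V. D. Tonchev, *Entanglement-assisted quantum low-density parity-check codes*, arXiv:1008.4747.
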